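\documentclass[11pt,a4paper]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{\Alph{assumption}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bE}{\overline{\mathbb{E}}}
\newcommand{\bP}{\overline{\mathbb{P}}}
\newcommand{\vt}{\vartheta}
\newcommand{\wh}{\widehat}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
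\newcommand{\II}{\mathcal{I}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\weak}{\stackrel{\mathcal{D}}{\longrightarrow}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator*{\argmin}{arg\,min}

\title{Efficient estimation of hidden Markov models\\[2mm] on general state spaces\\[2mm] via indirect inference}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the maximum likelihood estimator of a hidden Markov model on a general state space is asymptotically normal and efficient, without assuming a compact state space, a uniform minorization, or any rate at which the filter forgets its initial condition. The results hold for partially observed Markov chains under a qualitative nondegeneracy condition, which cannot be dropped. First, we show that the observations are locally asymptotically normal as soon as the chain is ergodic and its transition kernel is differentiable in quadratic mean. Next, we fit an auxiliary Markov model of finite order to the quantized observations. Under polynomial mixing, the information in the auxiliary estimator increases with the order to the full Fisher information. Hence, in an identifiable model with non-singular information, an auxiliary model of finite order determines the parameter at the rate $\sqrt n$, and the indirect estimator comes arbitrarily close to efficiency. Finally, we use the auxiliary estimator to localize the likelihood. This gives the Bernstein--von Mises theorem and, under a moment condition on the one-step score, the limit laws of the maximum likelihood estimator and of the likelihood ratio statistic.
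\end{abstract}

\noindent\emph{Keywords:} Bernstein--von Mises theorem, binding function, Fisher information, hidden Markov model, indirect estimator, local asymptotic normality, maximum likelihood, state space model

\section{Introduction}

This paper develops the asymptotic likelihood theory of hidden Markov models whose hidden chain lives on a general state space. A \emph{hidden Markov model} (HMM) consists of an unobserved Markov chain $(X_t)$ and of observations $(Y_t)$ which are conditionally independent given the chain,
\begin{equation}\label{HMM}
 X_t\mid X_{t-1}\sim Q_\vt(X_{t-1},\cdot),\qquad Y_t\mid X_t\sim G_\vt(X_t,\cdot).
\end{equation}
The parameter $\vt\in\R^d$ is to be estimated from $Y_1,\ldots,Y_n$. In stochastic volatility, tracking and population models the hidden state is real or vector valued and its range is unbounded. Likelihood inference is routine in these models, see \citet{CMR}. The usual standard errors presuppose that the maximum likelihood estimator (MLE) is asymptotically normal, with the inverse Fisher information as covariance matrix.

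For finite hidden and observed alphabets this was proved by \citet{BP}. For a finite hidden state space and general observations, \citet{BR} obtained local asymptotic normality (LAN), and \citet{BRR} obtained the asymptotic normality of the MLE. A Bernstein--von Mises theorem is due to \citet{dGS}. Further results with finitely many hidden states are in \citet{KS} and \citet{PPS}. \citet{JP}, \citet{DM01} and \citet{DMR} allow a continuous hidden state, but they bound its transition density away from zero and infinity. This essentially confines the state to a compact set. An approach to general state spaces by iterated random functions was proposed by \citet{Fuh}; see the objections of \citet{Jensen}, the reply published with them, and \citet{FuhPang}. The common basis of this literature is quantitative forgetting: the filter, and its derivatives with respect to $\vt$, must lose their dependence on the remote past sufficiently fast. Such estimates are hard to obtain on unbounded spaces, since the chain conditioned on the observations is not known to inherit the mixing rate of the original chain.

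For consistency this obstacle was removed by \citet{DMOvH}; see also \citet{DM12} for misspecified models and \citet{DOR} for posterior consistency. To the best of our knowledge, it has remained open whether LAN, asymptotic normality and efficiency also hold under hypotheses on the unconditioned model alone. We show that they do. LAN requires no mixing rate at all. For the MLE we need polynomial mixing of the unconditioned chain, one derivative of its transition density, and moments of the one-step score.

Our route to the MLE is indirect inference, which goes back to \citet{Smith}, \citet{GMR} and \citet{GT}. We follow the scheme by which \citet{FK} construct robust estimators for continuous-time ARMA processes. They fit an auxiliary autoregression of finite order to observations which are not autoregressive, prove that the binding function from the model parameter to the auxiliary parameter is injective once the order is large enough, and invert it by simulation. Only averages over windows of fixed length occur in this scheme, so mixing of the unconditioned process is all that is needed. We take a finite-order Markov chain for the quantized observations as auxiliary model. We show that its binding function determines the true parameter with a Lipschitz bound once the order is large enough. The auxiliary estimator then separates the true parameter from all parameters outside a ball of radius $O(n^{-1/2})$, and this forces the likelihood to be small outside the ball. It is this argument that replaces the analysis of the Hessian of the log-likelihood. We also obtain that indirect inference approaches the efficiency bound as the order grows, which is the type of statement that \citet{GL} studied for partially observed diffusions.

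The second ingredient is a soft proof of LAN. If the hidden state is revealed at both ends of the sample, the Fisher information becomes subadditive in the sample size. Consequently the score hardly changes when the two revealed states are moved a fixed distance outwards. A change of measure then shows that it cannot depend on them. Revealing hidden states is familiar from the entropy bounds of \citet{Birch}. The role of nondegeneracy is suggested by the work of \citet{vH} and \citet{TvH} on filter stability, although we do not use their theorems. The passage from a complete to an incomplete experiment follows \citet{LCY}, who treat independent observations. Tests built on window averages were used for consistency by \citet{DMOvH}, and our treatment of the likelihood ratio as a random field is that of \citet{IH}.

Section~\ref{sec:prelim} introduces the model and the auxiliary model. Section~\ref{sec:LAN} contains the LAN theorem. In Section~\ref{sec:ind} we study the binding function and the indirect estimator, and in Section~\ref{sec:MLE} we derive the results on the MLE and the posterior. Examples and a counterexample follow in Section~\ref{sec:ex}, and concluding remarks in Section~\ref{sec:concl}. All proofs are collected in Section~\ref{sec:proofs}.

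\subsubsection*{Notation}
We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|_q$ for the $L^q$-norm of a random vector, and $\|\mu-\nu\|_\TV=\sup_B|\mu(B)-\nu(B)|$. Symmetric matrices are compared in the positive semidefinite order, and $V^+$ is the Moore--Penrose inverse of $V$. We put $Y_{i:j}=(Y_i,\ldots,Y_j)$. The projection of $x$ onto the centered ball of radius $M$ is $[x]_M$. Convergence in distribution is denoted by $\weak$. The value of the constant $C$ is not fixed.

\section{Preliminaries}\label{sec:prelim}

\subsection{The partially observed Markov model}

Let $\Theta\subseteq\R^d$, and let the true parameter $\vt_0$ be an interior point of $\Theta$. Under $\P_\vt$, the process $(Z_t)_{t\ge0}$ is a Markov chain on a Polish space with initial law and transition kernel
\[
 \lambda_\vt(z)\,\kappa_0(\mathrm dz),\qquad K_\vt(z,\mathrm dz')=p_\vt(z,z')\,\kappa(z,\mathrm dz').
\]
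Here $\kappa_0$ is a fixed probability measure and $\kappa$ is a fixed Markov kernel. The initial law may be the invariant law, but it may also be a fixed law such as a point mass. We observe
\[
 Y_t=\varphi(Z_t),\qquad t=1,\ldots,n,
\]
where $\varphi$ is a known measurable map into a Polish space $\mathsf Y$. The model \eqref{HMM} corresponds to $Z_t=(X_t,Y_t)$. We write $\FF_t$ for the $\sigma$-field generated by the chain up to time $t$.

Let $\Q$ be the law of the chain with initial law $\kappa_0$ and kernel $\kappa$. The complete likelihood and the observed likelihood are
\[
 F_n(\vt)=\lambda_\vt(Z_0)\prod_{t=1}^np_\vt(Z_{t-1},Z_t),\qquad \LL_n(\vt)=\E_\Q[F_n(\vt)\mid Y_{1:n}].
\]
For $u\in U_n:=\sqrt n(\Theta-\vt_0)$ we put
\[
 L_n(u)=\LL_n(\vt_0+u/\sqrt n)\big/\LL_n(\vt_0).
\]
We abbreviate $K=K_{\vt_0}$, $\P=\P_{\vt_0}$ and $\E=\E_{\vt_0}$.

\begin{assumption}\label{A}\strut
\begin{itemize}
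\item[(A.1)] $K$ has an invariant probability measure $\mu$, and as $k\to\infty$,
\[
 \overline\beta_k:=\int\|K^k(z,\cdot)-\mu\|_\TV\,\mu(\mathrm dz)\to0,\qquad \|\P(Z_k\in\cdot)-\mu\|_\TV\to0.
\]
We denote by $\bP$ the law of the stationary chain $(Z_t)_{t\in\mathbb Z}$ with kernel $K$ and marginal $\mu$.
\item[(A.2)] There is an $\R^d$-valued function $s$ with $\bE|s(Z_0,Z_1)|^2<\infty$ such that, as $h\to0$,
\[
 \iint\Big(\sqrt{p_{\vt_0+h}}-\sqrt{p_{\vt_0}}-\tfrac12h^Ts\sqrt{p_{\vt_0}}\Big)^2(z,z')\,\kappa(z,\mathrm dz')\,\mu(\mathrm dz)=o(|h|^2).
\]
For every $k$, the law of $Z_{0:k}$ under $\P_\vt$ is continuous in total variation at $\vt_0$.
\item[(A.3)] There is an integer $\tau\ge1$ such that $Y_{t-\tau+1:t}$ is $\bP$-a.s.\ a function of $Z_t$, and for every $k>\tau$ there is a probability measure $\nu_k$ on $\mathsf Y^{k-\tau}$ with
\[
 \bP\big((Z_0,Z_k)\in\cdot\big)\otimes\nu_k\ \ll\ \bP\big(((Z_0,Z_k),Y_{1:k-\tau})\in\cdot\big).
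\]
\end{itemize}
\end{assumption}

\begin{remark}\strut
\begin{itemize}
\item[(i)] Every aperiodic positive Harris recurrent chain satisfies (A.1).
\item[(ii)] (A.1) and (A.2) are standard conditions for LAN of the fully observed chain, cf.\ \citet{Roussas}. For bounded $g$, differentiating the constant $\iint g(z)K_\vt(z,\mathrm dz')\mu(\mathrm dz)$ gives $\bE[g(Z_0)s(Z_0,Z_1)]=0$. Hence $\bE[s(Z_0,Z_1)\mid Z_0]=0$.
\item[(iii)] (A.3) is the nondegeneracy condition. It says that some observation patterns remain possible whatever the states before and after them are. It concerns null sets only.
\end{itemize}
\end{remark}

\begin{lemma}\label{lem:A3}
Let $K$ have an invariant probability measure. Each of the following conditions at $\vt_0$ implies (A.3).
\begin{itemize}
\item[(a)] All the measures $K(z,\cdot)$ are equivalent. The map $\varphi$ is arbitrary.
\item[(b)] The model is the HMM \eqref{HMM}, and some probability measure $\nu$ satisfies $\nu\ll G_{\vt_0}(x,\cdot)$ for all $x$. The kernel $Q_{\vt_0}$ is arbitrary.
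\item[(c)] The model is an autoregression with Markov regime: $Z_t=(X_t,Y_{t-\tau+1:t})$, the law of $X_t$ given $\FF_{t-1}$ is $Q_{\vt_0}(X_{t-1},\cdot)$, and the law of $Y_t$ given $\FF_{t-1}$ and $X_t$ is equivalent to a fixed probability measure $\nu$.
\end{itemize}
\end{lemma}

In particular, an HMM satisfies (A.3) if its transition density is positive or if its emission density is positive.

\subsection{The auxiliary model of order $r$}

Assumption~\ref{A} suffices for LAN. For estimation we also need conditions on the other parameter values.

\begin{assumption}\label{B}\strut
\begin{itemize}
\item[(B.1)] $\Theta$ is compact and convex. For every $k$, the law of $Z_{0:k}$ under $\P_\vt$ is continuous in total variation on $\Theta$.
\item[(B.2)] Every $K_\vt$ has an invariant probability measure $\mu_\vt$. There is a $q\ge2$ with $q>d$ such that
\[
 \sum_{k\ge1}\beta_k^{1/q}<\infty,\qquad\text{where}\quad \beta_k:=\sup_{\vt\in\Theta}\sup_{t\ge0}\E_\vt\|K_\vt^k(Z_t,\cdot)-\mu_\vt\|_\TV .
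\]
\end{itemize}
\end{assumption}

Taking $t=0$, and then letting $t\to\infty$, we see that (B.2) implies (A.1) with $\overline\beta_k\le\beta_k$.

A \emph{window function} is a bounded measurable map $f$ from $\mathsf Y^r$, for some $r$, into a Euclidean space. With $\bE_\vt$ the expectation for the chain with kernel $K_\vt$ started from $\mu_\vt$, put
\[
 \pi_f(\vt)=\bE_\vt f(Y_{1:r}),\qquad \wh\pi_{n,f}=\frac1{n-r+1}\sum_{t=0}^{n-r}f(Y_{t+1:t+r}).
\]
Fix finite Borel partitions $\PP_1,\PP_2,\ldots$ of $\mathsf Y$, each refining the previous one, which together generate the Borel $\sigma$-field.

\begin{definition}
Let $\psi_r$ be the vector of the indicator functions of the sets $C_1\times\cdots\times C_r$ with $C_1,\ldots,C_r\in\PP_r$. We call $\pi_r:=\pi_{\psi_r}$ the \emph{binding function} of order $r$, and $\wh\pi_{n,r}:=\wh\pi_{n,\psi_r}$ the \emph{auxiliary estimator}.
\end{definition}

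The vector $\pi_r(\vt)$ specifies a stationary Markov chain with memory $r-1$ on the finite alphabet $\PP_r$. This auxiliary model is in general misspecified for every $r$. Its construction uses nothing about the model of interest.

\begin{lemma}\label{lem:moment}
Let Assumption~\ref{B} hold and let $f$ be a window function on $\mathsf Y^r$. Then $\pi_f$ is continuous, and for all $\vt\in\Theta$ and $n\ge2r$,
\[
 \E_\vt\big|\sqrt n(\wh\pi_{n,f}-\pi_f(\vt))\big|^q\le C,\qquad |\E_\vt\wh\pi_{n,f}-\pi_f(\vt)|\le C/n .
\]
\end{lemma}

\section{Local asymptotic normality}\label{sec:LAN}

In this section only Assumption~\ref{A} is in force. Until Theorem~\ref{thm:LAN} all expectations, norms and covariances refer to $\bP$. Put $s_t=s(Z_{t-1},Z_t)$ and $\II=\Cov(s_1)$. For $i\le j$ define
\[
 S_{i,j}=\sum_{t=i+1}^js_t,\qquad \GG_{i,j}=\sigma(Z_i,Y_{i+1:j},Z_j),\qquad A_{i,j}=\bE[S_{i,j}\mid\GG_{i,j}],
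\]
and
\[
 \Gamma_n=\Cov(A_{0,n}),\qquad H_n=H_n(Y_{1:n})=\bE[S_{0,n}\mid Y_{1:n}].
\]
Thus $S_{0,n}$ is the score of the complete data and $H_n$ is the score of the observations. The intermediate score $A_{0,n}$ belongs to a statistician who is also told the first and the last state.

\begin{lemma}\label{lem:sub}\strut
\begin{itemize}
\item[(a)] The limit $\JJ:=\lim_{n\to\infty}\Gamma_n/n$ exists, and $0\le\JJ\le\Gamma_l/l\le\II$ for all $l\ge1$.
\item[(b)] For fixed $k,k'\ge0$ we have $\|A_{-k,n+k'}-A_{0,n}\|_2=o(\sqrt n)$.
\item[(c)] For fixed $0\le i<l$ and $N=\lfloor(n-i)/l\rfloor$,
\[
 \frac1n\Cov\Big(\sum_{b=0}^{N-1}A_{i+bl,\,i+(b+1)l}-A_{0,n}\Big)\to\frac{\Gamma_l}l-\JJ .
\]
\item[(d)] The sequence $(|A_{0,n}|^2/n)_{n\ge1}$ is uniformly integrable.
\end{itemize}
\end{lemma}

The next proposition removes the two revealed states. It is the only place where (A.3) is used.

\begin{proposition}\label{prop:remove}
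We have $\|A_{0,n}-H_n\|_2=o(\sqrt n)$. In particular, $\Cov(H_n)/n\to\JJ$.
\end{proposition}

Hence $\JJ$ is the \emph{Fisher information per observation}. The part of the complete score which is not observed is asymptotically Gaussian and independent of the data.

\begin{proposition}\label{prop:cclt}
For every $v\in\R^d$, in $L^1(\bP)$,
\[
 \bE\Big[\exp\big(\mathrm iv^T(S_{0,n}-H_n)/\sqrt n\big)\,\Big|\,Z_0,Y_{1:n}\Big]\to\exp\big(-\tfrac12v^T(\II-\JJ)v\big).
\]
\end{proposition}

\begin{theorem}\label{thm:LAN}
Let Assumption~\ref{A} hold. There are integers $k_n\to\infty$, $k_n\le n^{1/4}$, such that the statistics $\Delta_n=n^{-1/2}H_{n-k_n}(Y_{k_n+1:n})$ have the following properties. Under $\P$ and under $\bP$,
\[
 \Delta_n\weak\NN(0,\JJ),
\]
and for every sequence $u_n\to u$ in $\R^d$,
\[
 \log L_n(u_n)=u^T\Delta_n-\tfrac12u^T\JJ u+o_\P(1).
\]
\end{theorem}

\begin{remark}
The matrix $\JJ$ may be singular here. Since Theorem~\ref{thm:LAN} applies to every one-dimensional submodel which satisfies (A.2), it also provides the expansion needed for information bounds in semiparametric HMMs.
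\end{remark}

\section{Indirect estimation}\label{sec:ind}

From now on Assumptions~\ref{A} and~\ref{B} hold. For a window function $f$ put $\xi_{n,f}=\sqrt n(\wh\pi_{n,f}-\pi_f(\vt_0))$.

\begin{lemma}\label{lem:clt}
The limits
\[
 V_f=\lim_{n\to\infty}\bE[\xi_{n,f}\xi_{n,f}^T],\qquad D_f=\lim_{n\to\infty}n^{-1/2}\,\bE[\xi_{n,f}H_n^T]
\]
exist. If $u_n\to u$, then $\xi_{n,f}\weak\NN(D_fu,V_f)$ under $\P_{\vt_0+u_n/\sqrt n}$. The function $\pi_f$ is differentiable at $\vt_0$ with derivative $D_f$.
\end{lemma}

Write $V_r$ and $D_r$ for the matrices belonging to $\psi_r$. The information in the auxiliary estimator is
\[
 \JJ_r:=D_r^TV_r^+D_r .
\]
The next theorem says that no information is lost as the order grows.

\begin{theorem}\label{thm:info}
The range of $D_r$ is contained in that of $V_r$, and
\[
 \JJ_1\le\JJ_2\le\ldots\le\JJ,\qquad \lim_{r\to\infty}\JJ_r=\JJ .
\]
Moreover, $\JJ$ is non-singular if and only if $D_f$ has rank $d$ for some window function $f$.
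\end{theorem}

A criterion of this kind for non-singularity was obtained by \citet{Douc} under uniform ergodicity assumptions. We now add the two usual identification conditions.

\begin{assumption}\label{C}\strut
\begin{itemize}
\item[(C.1)] For $\vt\ne\vt_0$, the stationary laws of $(Y_t)$ under $\vt$ and under $\vt_0$ are different.
\item[(C.2)] $\JJ$ is non-singular.
\end{itemize}
\end{assumption}

\begin{corollary}\label{cor:bind}
Let Assumptions~\ref{A}--\ref{C} hold. There is an $r_0$ such that for every $r\ge r_0$ the matrix $\JJ_r$ is non-singular and, for some $c_r>0$,
\begin{equation}\label{eq:bind}
 |\pi_r(\vt)-\pi_r(\vt_0)|\ge c_r|\vt-\vt_0|\qquad\text{for all }\vt\in\Theta .
\end{equation}
\end{corollary}

The binding function is rarely explicit, so it is evaluated by simulation. Let $\Theta_n\subseteq\Theta$ be a $1/n$-net of $\Theta$ with $O(n^d)$ points. For each $\vt\in\Theta_n$, simulate $n^3$ observations under $\P_\vt$ and let $\wh\pi^{\mathrm S}_{n,r}(\vt)$ be the auxiliary estimator computed from them.

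\begin{definition}
For a symmetric positive definite matrix $\Omega$, the \emph{indirect estimator} is
\[
 \wh\vt_n^{\mathrm{Ind}}=\argmin_{\vt\in\Theta_n}\ [\wh\pi_{n,r}-\wh\pi^{\mathrm S}_{n,r}(\vt)]^T\,\Omega\,[\wh\pi_{n,r}-\wh\pi^{\mathrm S}_{n,r}(\vt)] .
\]
\end{definition}

\begin{theorem}\label{thm:ind}
Let Assumptions~\ref{A}--\ref{C} hold and let $r\ge r_0$. Put $B_\Omega=(D_r^T\Omega D_r)^{-1}D_r^T\Omega$. Then, under $\P$,
\[
 \sqrt n(\wh\vt_n^{\mathrm{Ind}}-\vt_0)\weak\NN(0,B_\Omega V_rB_\Omega^T).
\]
For $\Omega=V_r^++(\mathrm{Id}-V_rV_r^+)$ the covariance matrix equals $\JJ_r^{-1}$, which decreases to $\JJ^{-1}$ as $r\to\infty$.
\end{theorem}

\section{The maximum likelihood estimator and the posterior}\label{sec:MLE}

\subsection{Asymptotic normality of the maximum likelihood estimator}

To control a supremum over $\vt$ we need somewhat more smoothness. Logarithmic derivatives are set to zero where the density vanishes.

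\begin{assumption}\label{D}\strut
\begin{itemize}
\item[(D.1)] The functions $\vt\mapsto\lambda_\vt(z)$ and $\vt\mapsto p_\vt(z,z')$ are non-negative and continuously differentiable on a neighborhood of $\Theta$. For all $z$ and all $\vt\in\Theta$ we have $\int\nabla_\vt p_\vt(z,z')\,\kappa(z,\mathrm dz')=0$.
\item[(D.2)] There is an $m\ge2$ with $1/m+1/q<1/d$ such that
\[
 \sup_{\vt\in\Theta}\E_\vt|\nabla_\vt\log\lambda_\vt(Z_0)|^m<\infty,\qquad
 \sup_{\vt\in\Theta}\sup_{t\ge1}\E_\vt|\nabla_\vt\log p_\vt(Z_{t-1},Z_t)|^m<\infty .
\]
\end{itemize}
\end{assumption}

If $\beta_k$ decays geometrically, any $m\ge2$ with $m>d$ is admissible. By Lemma~\ref{lem:incr} below, $\LL_n$ has a version which is continuous on $\Theta$. We use this version and let $\wh\vt_n^{\mathrm{ML}}$ be any measurable maximizer. The main result of the paper is the following.

\begin{theorem}\label{thm:MLE}
Let Assumptions~\ref{A}--\ref{D} hold. Then, under $\P$,
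\[
 \sqrt n(\wh\vt_n^{\mathrm{ML}}-\vt_0)=\JJ^{-1}\Delta_n+o_\P(1)\weak\NN(0,\JJ^{-1})
\]
and
\[
 2\log\frac{\LL_n(\wh\vt_n^{\mathrm{ML}})}{\LL_n(\vt_0)}=\Delta_n^T\JJ^{-1}\Delta_n+o_\P(1)\weak\chi_d^2 .
\]
The MLE is regular at $\vt_0$ and efficient in the sense of H\'ajek's convolution theorem.
\end{theorem}

The proof combines Theorem~\ref{thm:LAN} with two lemmas. The first one turns the bound \eqref{eq:bind} for the binding function into a bound for the likelihood. For $R>0$ let
\[
 E_n(R)=\big\{|\wh\pi_{n,r_0}-\pi_{r_0}(\vt_0)|\le R/\sqrt n\big\}.
\]

\begin{lemma}\label{lem:loc}
Let Assumptions~\ref{A}--\ref{C} hold. For all $R>0$, $n\ge2r_0$ and $u\in U_n$ with $|u|\ge2R/c_{r_0}$,
\[
 \P(E_n(R)^c)\le CR^{-q},\qquad \E\big[\mathbf 1_{E_n(R)}L_n(u)\big]\le C|u|^{-q}.
\]
\end{lemma}

The second lemma says that the observed likelihood inherits the smoothness of the complete likelihood.

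\begin{lemma}\label{lem:incr}
Let (B.1) and Assumption~\ref{D} hold. Then $\LL_n$ has a continuous version, and
\[
 \E\big|L_n(u)^{1/m}-L_n(v)^{1/m}\big|^m\le C|u-v|^m\qquad\text{for all }n\ge1\text{ and }u,v\in U_n .
\]
\end{lemma}

\subsection{The posterior distribution and the initial law}

The Bayesian counterpart of Theorem~\ref{thm:MLE} does not need Assumption~\ref{D}.

\begin{theorem}\label{thm:BvM}
Let Assumptions~\ref{A}--\ref{C} hold. Let the prior have a bounded Lebesgue density on $\Theta$ which is continuous and positive at $\vt_0$. Then the total variation distance between the posterior law of $\sqrt n(\vt-\vt_0)$ and $\NN(\JJ^{-1}\Delta_n,\JJ^{-1})$ tends to zero in $\P$-probability.
\end{theorem}

In practice the data are often stationary while the likelihood is computed from a convenient initial law. This does not affect the results.

\begin{corollary}\label{cor:init}
Consider the HMM \eqref{HMM} and suppose that all the measures $G_{\vt_0}(x,\cdot)$ are equivalent. Then the convergence statements of Theorems~\ref{thm:MLE} and~\ref{thm:BvM} also hold when the data are generated by $\bP$.
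\end{corollary}

\section{Examples}\label{sec:ex}

In the first two examples, Lebesgue measure may be replaced by an equivalent probability measure without changing the scores. Differentiability in quadratic mean follows from \citet[Lemma~7.6]{vdV}, applied to the family $\mu(\mathrm dz)K_\vt(z,\mathrm dz')$.

\begin{example}[Stochastic volatility]
Let
\[
 X_t=\alpha X_{t-1}+\sigma\varepsilon_t,\qquad Y_t=\exp\big((c+X_t)/2\big)\,\varepsilon_t',
\]
with independent standard normal $\varepsilon_t,\varepsilon_t'$ and a stationary start. The parameter $\vt=(c,\alpha,\sigma)$ ranges over a compact convex subset of $\R\times(-1,1)\times(0,\infty)$. For $\alpha\ne0$ the hidden chain has no uniform minorization.

Condition (A.3) holds by Lemma~\ref{lem:A3}. Comparing normal laws gives $\|K_\vt^k((x,y),\cdot)-\mu_\vt\|_\TV\le C(1+|x|)\rho^k$ with some $\rho<1$, so Assumption~\ref{B} holds for every $q$. The one-step score is
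\[
 \big((\varepsilon_t'^2-1)/2,\ X_{t-1}\varepsilon_t/\sigma,\ (\varepsilon_t^2-1)/\sigma\big),
\]
and the initial score is also a polynomial in normal variables. Hence Assumption~\ref{D} holds.

To verify Assumption~\ref{C}, let $\gamma_0=\sigma^2/(1-\alpha^2)$ and $\gamma_1=\alpha\gamma_0$, and let $\chi$ be the characteristic function of $\log\varepsilon_1'^2$. Choose $v>0$ so small that $\chi(v)\ne0$ and $v|c|<1$ on $\Theta$. The window function $f(y_1,y_2)=(e^{\mathrm iv\log y_1^2},e^{\mathrm iv\log y_1^2y_2^2})$ has
\[
 \pi_f(\vt)=\big(\chi(v)e^{\mathrm ivc-v^2\gamma_0/2},\ \chi(v)^2e^{2\mathrm ivc-v^2(\gamma_0+\gamma_1)}\big).
\]
Thus $\vt$ is a smooth function of $\pi_f(\vt)$. This gives (C.1) and, by Theorem~\ref{thm:info}, (C.2). All our results therefore hold at every interior point of $\Theta$.
\end{example}

\begin{example}[Arbitrary functions of a nonlinear autoregression]
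Let $Z_t=g_\vt(Z_{t-1})+\varepsilon_t$ in a Euclidean space, with standard normal noise and a fixed starting point, and let $\Theta$ be compact and convex. Suppose that $|g_\vt(z)|\le\rho|z|+C$ with $\rho<1$, and that $g_\vt(z)$ is continuously differentiable in $\vt$ with a derivative of polynomial growth in $z$, uniformly on a neighborhood of $\Theta$. Let $\varphi$ be any measurable map, for instance one coordinate, its sign, or a rounded value.

Lemma~\ref{lem:A3}(a) gives (A.3). The function $1+|z|$ satisfies a geometric drift condition and the kernels have a common minorization on each ball, uniformly in $\vt$. Harris' theorem \citep{HM} therefore gives (B.2) for every $q$. All moments of $Z_t$ are bounded uniformly in $t$ and $\vt$, and the score is $[\nabla_\vt g_\vt(Z_{t-1})]^T\varepsilon_t$. Hence Assumptions~\ref{A}, \ref{B} and~\ref{D} hold, and the MLE is asymptotically normal and efficient whenever Assumption~\ref{C} holds.
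\end{example}

\begin{example}[Nondegeneracy cannot be dropped]
This is a variant of the counterexample to filter stability of \citet{Kaijser}. Let $(W_t)$ be independent signs with mean $\vt\in[-\frac12,\frac12]$. Put $Z_t=(W_{t-1},W_t)$, $Y_t=W_{t-1}W_t$ and $\vt_0=0$. Then (A.1), (A.2) and Assumptions~\ref{B} and~\ref{D} hold. The observations determine $W_{0:n}$ up to a global sign, so
\[
 L_n(u)=\frac12\prod_{t=0}^n\Big(1+\frac{uW_t}{\sqrt n}\Big)+\frac12\prod_{t=0}^n\Big(1-\frac{uW_t}{\sqrt n}\Big)\weak e^{-u^2/2}\cosh(u\zeta),\qquad\zeta\sim\NN(0,1).
\]
For $u\ne0$ the logarithm of the limit is not constant and is bounded below. It is therefore not Gaussian, and LAN fails.
\end{example}

\section{Conclusion}\label{sec:concl}

The classical likelihood theory extends to nondegenerate partially observed Markov chains on general state spaces, under assumptions which involve only the unconditioned chain. Local asymptotic normality needs no more than the conditions for the fully observed chain, together with (A.3). Under polynomial mixing, auxiliary models of finite order carry almost all of the Fisher information. They yield nearly efficient indirect estimators, and they localize the likelihood, which leads to the limit theorems for the MLE and the posterior.

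The proofs are qualitative. They bound neither the order $r_0$ nor the speed of convergence to the normal law, and they assume a correctly specified transition kernel. Assumption~\ref{D} asks for more than $d$ moments of the score, whereas the results for compact state spaces ask for second derivatives and for envelopes over the hidden state. Neither of these smoothness conditions contains the other.

\section{Proofs}\label{sec:proofs}

We use the following standard facts. For martingale differences $M_t$ and $q\ge2$, Burkholder's inequality gives
\begin{equation}\label{eq:burk}
 \Big\|\sum_{t=1}^nM_t\Big\|_q\le C\sqrt n\,\max_{t\le n}\|M_t\|_q .
\end{equation}
Stationary ergodic square integrable martingale differences satisfy the central limit theorem. For both results see \citet{HH}. By (A.1) the chain is mixing under $\bP$, so every power of the shift is ergodic. Le Cam's third lemma is used as in \citet[Example~6.7]{vdV}.

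\subsection{Proofs of Section~\ref{sec:prelim}}

\begin{proof}[Proof of Lemma~\ref{lem:A3}]
(a) Take $\tau=1$. All $K(z,\cdot)$ are equivalent to $\mu$, so the law of $Z_{0:k}$ is equivalent to $\mu^{\otimes(k+1)}$. The claim follows with $\nu_k=(\mu\circ\varphi^{-1})^{\otimes(k-1)}$.

(b) Take $\tau=1$ and $\nu_k=\nu^{\otimes(k-1)}$. Given $X_{0:k}$, $Y_0$ and $Y_k$, the law of $Y_{1:k-1}$ is $\bigotimes_{t=1}^{k-1}G_{\vt_0}(X_t,\cdot)$, which dominates $\nu_k$. If a set is null for the law of $((Z_0,Z_k),Y_{1:k-1})$, its section at $(Z_0,Z_k)$ is a.s.\ null for this product measure, and hence for $\nu_k$.

(c) Given $Z_0$, the law of $(X_k,Y_{1:k})$ is equivalent to $Q_{\vt_0}^k(X_0,\cdot)\otimes\nu^{\otimes k}$. Since $Z_k=(X_k,Y_{k-\tau+1:k})$, the claim follows with $\nu_k=\nu^{\otimes(k-\tau)}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:moment}]
We may assume that $f$ is real and $|f|\le1$. Let $\eta_t=f(Y_{t+1:t+r})-\pi_f(\vt)$, and put $\beta_k=1$ for $k\le0$. For $0\le i<t$ the Markov property gives $|\E_\vt[\eta_t\mid\FF_i]|\le2\|K_\vt^{t-i}(Z_i,\cdot)-\mu_\vt\|_\TV$. The total variation distance is at most one. Therefore, under $\P_\vt$ and for all $i,t\ge0$,
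\begin{equation}\label{eq:cond}
 \|\E_\vt[\eta_t\mid\FF_i]\|_q\le2\beta_{t-i}^{1/q},\qquad|\E_\vt\eta_t|\le2\beta_t .
\end{equation}
The second bound gives the estimate for the bias. It also shows that $\pi_f$ is the uniform limit of the functions $\vt\mapsto\E_\vt f(Y_{t+1:t+r})$, which are continuous by (B.1).

For the moment bound write
\[
 \eta_t=\E_\vt[\eta_t\mid\FF_0]+\sum_{j=0}^{t+r-1}M_{t,j},\qquad M_{t,j}=\E_\vt[\eta_t\mid\FF_{t+r-j}]-\E_\vt[\eta_t\mid\FF_{t+r-j-1}].
\]
For fixed $j$ the $M_{t,j}$ are martingale differences in $t$. By \eqref{eq:burk} and \eqref{eq:cond},
\[
 \Big\|\sum_{t=0}^{n-r}\eta_t\Big\|_q\le2\sum_{t\ge0}\beta_t^{1/q}+C\sqrt n\sum_{j\ge0}\big(\beta_{j-r}^{1/q}+\beta_{j-r+1}^{1/q}\big)\le C\sqrt n .\qedhere
\]
\end{proof}

\subsection{Proofs of Section~\ref{sec:LAN}}

\begin{proof}[Proof of Lemma~\ref{lem:sub}]
Let $i_0\le i_1\le\ldots\le i_N$ and $\GG=\bigvee_{b=1}^N\GG_{i_{b-1},i_b}$. Given $Z_{i_0},\ldots,Z_{i_N}$, the segments $Z_{i_{b-1}:i_b}$ are independent, and the law of each depends only on its two endpoints. Conditioning further on a function of each segment preserves independence. Thus
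\begin{equation}\label{eq:bridge}
\begin{gathered}
 \text{given $\GG$, the segments $Z_{i_{b-1}:i_b}$ are independent,}\\
 \text{and the $b$-th has its conditional law given $\GG_{i_{b-1},i_b}$.}
\end{gathered}
\end{equation}
In particular, $\bE[S_{i_0,i_N}\mid\GG]=\sum_bA_{i_{b-1},i_b}$. The summands are orthogonal, because $A_{i,j}$ is a function of $Z_{i:j}$ and
\begin{equation}\label{eq:md}
 \bE[A_{i,j}\mid\FF_i]=\bE[A_{i,j}\mid Z_i]=\bE[S_{i,j}\mid Z_i]=0 .
\end{equation}
Since $\GG_{i_0,i_N}\subseteq\GG$, the vector $A_{i_0,i_N}$ is the conditional expectation of this sum given $\GG_{i_0,i_N}$. Hence
\begin{equation}\label{eq:pyth}
 \Cov\Big(\sum_{b=1}^NA_{i_{b-1},i_b}-A_{i_0,i_N}\Big)=\sum_{b=1}^N\Gamma_{i_b-i_{b-1}}-\Gamma_{i_N-i_0}.
\end{equation}

(a) By \eqref{eq:pyth}, the sequence $u^T\Gamma_nu$ is subadditive for every $u$. By Fekete's lemma $u^T\Gamma_nu/n$ converges to its infimum, and polarization gives the matrix limit. Finally, $\Gamma_l\le\Cov(S_{0,l})=l\II$.

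(b) Apply \eqref{eq:pyth} to the points $-k,0,n,n+k'$. The right-hand side is $o(n)$ by (a). The norms of $A_{-k,0}$ and $A_{n,n+k'}$ do not depend on $n$.

(c) Apply \eqref{eq:pyth} to the points $0,i,i+l,\ldots,i+Nl,n$. The right-hand side, divided by $n$, tends to $\Gamma_l/l-\JJ$. The first and the last summand on the left are bounded in $L^2$.

(d) By the martingale central limit theorem, $|S_{0,n}|^2/n$ converges in distribution to a variable with mean $\operatorname{tr}\II$. This is also the mean of $|S_{0,n}|^2/n$, so the sequence is uniformly integrable. Now use $|A_{0,n}|^2\le\bE[|S_{0,n}|^2\mid\GG_{0,n}]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:remove}]
Fix $k>\tau$ and $\eta>0$. Put
\[
 Y^-=Y_{-k+1:-\tau},\quad Y^\circ=Y_{-\tau+1:n},\quad Y^+=Y_{n+1:n+k-\tau},\quad O=(Z_{-k},Y^-,Y^+,Z_{n+k}).
\]
By (A.3) we may regard $Y^\circ$ as a function of $Z_{0:n}$, and $Y_{n+k-\tau+1:n+k}$ as a function of $Z_{n+k}$. Hence $A_{-k,n+k}=a_n(O,Y^\circ)$ for a measurable function $a_n$. The event
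\[
 B_n=\big\{|a_n(O,Y^\circ)-A_{0,n}|>\eta\sqrt n\big\}
\]
is determined by $(O,Z_{0:n})$, and $\bP(B_n)\to0$ by Lemma~\ref{lem:sub}(b). We change the measure in two steps so that $O$ becomes independent of $Z_{0:n}$.

\textbf{Step 1. Resampling the outer observations.}
Let $\varrho=\varrho(Z_0,Y_{1:k-\tau},Z_k)$ be the density provided by (A.3). Define $\P_n'=\varrho^-\varrho^+\cdot\bP$, where
\[
 \varrho^-=\varrho(Z_{-k},Y^-,Z_0),\qquad\varrho^+=\varrho(Z_n,Y^+,Z_{n+k}).
\]
Let $\Xi=(Z_{-k},Z_{0:n},Z_{n+k})$. Under $\bP$ and given $\Xi$, the vectors $Y^-$ and $Y^+$ are independent. Their laws are the conditional laws given $(Z_{-k},Z_0)$ and given $(Z_n,Z_{n+k})$, and multiplication by $\varrho$ turns each of these into $\nu_k$. Therefore $\P_n'$ is a probability measure under which $\Xi$ has the same law as under $\bP$, and $(Y^-,Y^+)$ is independent of $\Xi$ with law $\nu_k\otimes\nu_k$.

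Moreover, $\P_n'(\varrho^\pm>M)=\bE[\varrho\mathbf 1_{\{\varrho>M\}}]$ for every $M$ and $n$. Thus
\[
 \P_n'(B_n)\le M^2\,\bP(B_n)+2\,\bE[\varrho\mathbf 1_{\{\varrho>M\}}].
\]
Letting $n\to\infty$ and then $M\to\infty$ gives $\P_n'(B_n)\to0$.

\textbf{Step 2. Resampling the outer states.}
Replacing $Z_{n+k}$ by an independent variable with law $\mu$ changes the law of $\Xi$ by at most $\overline\beta_k$ in total variation. Replacing next the law of $(Z_{-k},Z_0)$ by $\mu\otimes\mu$ changes it by at most $\overline\beta_k$ again. Let $\P_n''$ be the law under which $Z_{0:n}$ is the stationary chain and $O$ is independent of it with law $\mu\otimes\nu_k\otimes\nu_k\otimes\mu$. Then
\[
 \limsup_{n\to\infty}\P_n''(B_n)\le2\overline\beta_k .
\]
By Fubini's theorem there are deterministic values $o_n$ with
\[
 \limsup_{n\to\infty}\bP\big(|a_n(o_n,Y^\circ)-A_{0,n}|>\eta\sqrt n\big)\le2\overline\beta_k .
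\]

\textbf{Step 3. Convergence in $L^2$.}
The variable $[a_n(o_n,Y^\circ)/\sqrt n]_M$ is a function of $Y_{-\tau+1:n}$. By Step 2, the upper limit of its $L^2$-distance from $A_{0,n}/\sqrt n$ is at most
\[
 \eta+2M(2\overline\beta_k)^{1/2}+\sup_n\big\|A_{0,n}/\sqrt n-[A_{0,n}/\sqrt n]_M\big\|_2 .
\]
This is arbitrarily small if we choose first $M$ by Lemma~\ref{lem:sub}(d), and then $k$ and $\eta$. So $A_{0,n}$ is within $o(\sqrt n)$ in $L^2$ of a function of $Y_{-\tau+1:n}$. By stationarity, $A_{\tau,n}$ is within $o(\sqrt n)$ of a function of $Y_{1:n}$, and by Lemma~\ref{lem:sub}(b) so is $A_{0,n}$. The best approximation of $A_{0,n}$ by such a function is $\bE[A_{0,n}\mid Y_{1:n}]=H_n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cclt}]
Fix $l$. Let $N=\lfloor n/l\rfloor$, $R_b=S_{(b-1)l,bl}-A_{(b-1)l,bl}$ and $\GG=\sigma(Z_0,Z_l,\ldots,Z_{Nl},Z_n,Y_{1:n})$. By \eqref{eq:bridge}, the vectors $R_1,\ldots,R_N$ are independent and centered given $\GG$. The ergodic theorem gives
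\[
 \frac1n\sum_{b=1}^N\bE[R_bR_b^T\mid\GG]=\frac1n\sum_{b=1}^N\bE[R_bR_b^T\mid\GG_{(b-1)l,bl}]\to\II-\frac{\Gamma_l}l\quad\text{a.s.}
\]
The conditional Lindeberg sum has expectation at most $\bE[|R_1|^2\mathbf 1_{\{|R_1|>\epsilon\sqrt n\}}]$, which tends to zero. We apply the Lindeberg--Feller theorem to the conditional laws, along subsequences on which the Lindeberg sums converge a.s., and obtain
\[
 \bE\Big[\exp\Big(\mathrm iv^T\sum_{b=1}^NR_b/\sqrt n\Big)\,\Big|\,\GG\Big]\to\exp\big(-\tfrac12v^T(\II-\Gamma_l/l)v\big)\quad\text{in }L^1(\bP).
\]
The same holds given $\sigma(Z_0,Y_{1:n})\subseteq\GG$. By Lemma~\ref{lem:sub}(c) and Proposition~\ref{prop:remove},
\[
 \frac1n\Big\|S_{0,n}-H_n-\sum_{b=1}^NR_b\Big\|_2^2\to\operatorname{tr}(\Gamma_l/l-\JJ).
\]
Letting $l\to\infty$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:LAN}]
By (A.2) we can choose $k_n\to\infty$, $k_n\le n^{1/4}$, so slowly that the total variation distance between $\P_\vt$ and $\P$ on $\FF_{k_n}$ tends to zero uniformly in $|\vt-\vt_0|\le n^{-1/4}$. By (A.1),
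\begin{equation}\label{eq:transfer}
 \big\|\P\big((Z_t)_{t\ge k_n}\in\cdot\big)-\bP\big((Z_t)_{t\ge k_n}\in\cdot\big)\big\|_\TV\to0 .
\end{equation}
Put $\vt_n=\vt_0+u_n/\sqrt n$, $\Lambda_n=F_n(\vt_n)/F_n(\vt_0)$ and $T_n=S_{k_n,n}/\sqrt n$.

\textbf{Step 1. The complete experiment.}
Under $\P$,
\begin{equation}\label{eq:full}
 \log\Lambda_n=u^TT_n-\tfrac12u^T\II u+o_\P(1),\qquad T_n\weak\NN(0,\II).
\end{equation}
We recall the classical argument. The factor $F_{k_n}(\vt_n)/F_{k_n}(\vt_0)$ tends to one in probability. By \eqref{eq:transfer} we may study the other factors under $\bP$. Let
\[
 w_{nt}=2\big(\sqrt{p_{\vt_n}/p_{\vt_0}}\,(Z_{t-1},Z_t)-1\big),\qquad h_n(z)=\int\big(\sqrt{p_{\vt_n}}-\sqrt{p_{\vt_0}}\big)^2(z,z')\,\kappa(z,\mathrm dz').
\]
Then $\bE[w_{nt}\mid\FF_{t-1}]=-h_n(Z_{t-1})$. By (A.2), $\sqrt n\,w_{n1}\to u^Ts_1$ in $L^2$ and $nh_n(Z_0)\to\frac14\bE[(u^Ts_1)^2\mid Z_0]$ in $L^1$. With sums and maxima over $k_n<t\le n$, orthogonality of martingale differences and the ergodic theorem give
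\[
 \sum w_{nt}-u^TT_n\to-\tfrac14u^T\II u,\qquad\sum w_{nt}^2\to u^T\II u,\qquad\max|w_{nt}|\to0
\]
in probability. Expanding $2\sum\log(1+w_{nt}/2)$ yields \eqref{eq:full}.

\textbf{Step 2. The conditional law of $T_n$.}
For a bounded variable $X$ and a $\sigma$-field $\mathcal H$, the quantity $\E|\E[X\mid\mathcal H]|$ is the supremum of $|\E[Xg]|$ over $\mathcal H$-measurable $g$ with $|g|\le1$. It is therefore Lipschitz in the underlying law with respect to total variation. By Proposition~\ref{prop:cclt}, stationarity and \eqref{eq:transfer},
\[
 \E\big[e^{\mathrm iv^T(T_n-\Delta_n)}\mid Z_{k_n},Y_{k_n+1:n}\big]\to e^{-v^T(\II-\JJ)v/2}\quad\text{in }L^1(\P).
\]
By the Markov property the left-hand side does not change if we condition on $\FF_{k_n}$ as well. The tower property then gives
\begin{equation}\label{eq:cf}
 \E\big[e^{\mathrm iv^T(T_n-\Delta_n)}\mid Y_{1:n}\big]\to e^{-v^T(\II-\JJ)v/2}\quad\text{in }L^1(\P).
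\end{equation}
Multiply by $e^{\mathrm iv^T\Delta_n}$, take expectations and use \eqref{eq:full}. This shows $\Delta_n\weak\NN(0,\JJ)$ under $\P$, and by \eqref{eq:transfer} also under $\bP$.

The $L^1$-distance of characteristic functions with respect to a Gaussian weight metrizes weak convergence. So \eqref{eq:cf} also shows that the conditional law of $T_n-\Delta_n$ given $Y_{1:n}$ converges weakly to $\NN(0,\II-\JJ)$ in probability. Equivalently, their bounded Lipschitz distance tends to zero in probability.

\textbf{Step 3. The observed experiment.}
Let $g_M(x)=\min\{\exp(u^Tx-\frac12u^T\II u),M\}$, and let $\overline g_M(x)$ be the mean of $g_M$ under $\NN(x,\II-\JJ)$. The translates of $g_M$ are uniformly bounded and uniformly Lipschitz, so Step 2 gives
\[
 \E[g_M(T_n)\mid Y_{1:n}]=\overline g_M(\Delta_n)+o_\P(1).
\]
As $M\to\infty$, $\overline g_M(x)$ increases to $\exp(u^Tx-\frac12u^T\JJ u)$, locally uniformly by Dini's theorem. By \eqref{eq:full} and $\E\Lambda_n\le1$,
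\[
 \limsup_{n\to\infty}\E|\Lambda_n-g_M(T_n)|\le1-\lim_{n\to\infty}\E\min\{\Lambda_n,M\}=1-\int g_M\,\mathrm d\NN(0,\II),
\]
and the right-hand side tends to zero as $M\to\infty$. Since $\Delta_n$ is tight, we obtain
\[
 \E[\Lambda_n\mid Y_{1:n}]=\exp\big(u^T\Delta_n-\tfrac12u^T\JJ u\big)+o_\P(1),\qquad\E\Lambda_n\to1 .
\]
Finally, Bayes' formula gives $L_n(u_n)\ge\E[\Lambda_n\mid Y_{1:n}]$, and $\E L_n(u_n)\le1$. The difference of these two variables therefore tends to zero in $L^1(\P)$. Taking logarithms completes the argument.
\end{proof}

\subsection{Proofs of Section~\ref{sec:ind}}

\begin{proof}[Proof of Lemma~\ref{lem:clt}]
We use the martingale approximation of \citet{Gordin}. Under $\bP$ let $\eta_t=f(Y_{t-r+1:t})-\pi_f(\vt_0)$. As in \eqref{eq:cond}, $\|\bE[\eta_{t+j}\mid\FF_t]\|_2\le C\beta_{j-r}^{1/2}$, which is summable in $j$. Hence $\zeta_t=\sum_{j\ge1}\bE[\eta_{t+j}\mid\FF_t]$ converges in $L^2$, and $M_t=\eta_t+\zeta_t-\zeta_{t-1}$ is a stationary ergodic martingale difference sequence with
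\[
 \Big\|\xi_{n,f}-n^{-1/2}\sum_{t=1}^nM_t\Big\|_2\to0 .
\]
Since $\xi_{n,f}$ is a function of $Y_{1:n}$, we have $\bE[\xi_{n,f}H_n^T]=\bE[\xi_{n,f}S_{0,n}^T]$. So the limits exist, with $V_f=\bE[M_1M_1^T]$ and $D_f=\bE[M_1s_1^T]$.

Under $\bP$, the pair $(\xi_{n,f},T_n)$ is asymptotically centered normal with covariances $V_f$, $\II$ and cross-covariance $D_f$. The first $k_n$ summands of $\xi_{n,f}$ are negligible, so by \eqref{eq:transfer} the same holds under $\P$. By \eqref{eq:full} and Le Cam's third lemma, $\xi_{n,f}\weak\NN(D_fu,V_f)$ under $\P_{\vt_n}$, where $\vt_n=\vt_0+u_n/\sqrt n$.

Now write
\[
 \xi_{n,f}=\sqrt n\big(\wh\pi_{n,f}-\pi_f(\vt_n)\big)+\sqrt n\big(\pi_f(\vt_n)-\pi_f(\vt_0)\big).
\]
By Lemma~\ref{lem:moment}, the first term is bounded in $L^2(\P_{\vt_n})$ and its mean tends to zero. The left-hand side is tight, so the deterministic second term is bounded. Hence $\xi_{n,f}$ is bounded in $L^2(\P_{\vt_n})$, and its mean tends to $D_fu$. We conclude that $\sqrt n(\pi_f(\vt_0+u_n/\sqrt n)-\pi_f(\vt_0))\to D_fu$ whenever $u_n\to u$. The convergence is therefore uniform on $\{|u|\le1\}$. Writing a small vector $h$ as $u/\sqrt n$ with $n=\lfloor|h|^{-2}\rfloor$ gives differentiability.
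\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:info}]
We work under $\bP$ and fix $u\in\R^d$.

\textbf{Step 1. $\JJ_r\le\JJ$.}
For a real window function $f$, Lemma~\ref{lem:clt} and Proposition~\ref{prop:remove} give
\begin{equation}\label{eq:e}
 e(f):=\lim_{n\to\infty}\big\|\xi_{n,f}-u^TH_n/\sqrt n\big\|_2^2=V_f-2D_fu+u^T\JJ u\ge0 .
\end{equation}
Take $f=w^T\psi_r$. The quadratic function $w^TV_rw-2w^TD_ru+u^T\JJ u$ is non-negative. So $D_ru$ lies in the range of $V_r$, and
\[
 \min_we(w^T\psi_r)=u^T(\JJ-\JJ_r)u .
\]
Regarding $f$ as a function on a longer window does not change $e(f)$. The partitions are nested, so the minimum decreases in $r$. It remains to show that it tends to zero.

\textbf{Step 2. A window function which imitates the score.}
Let $\epsilon>0$ and write $A_t^*=u^TA_{t,t+l}/\sqrt l$. By Lemma~\ref{lem:sub}(d) there is an $M$ with $\|A_0^*-[A_0^*]_M\|_2\le\epsilon$ for all $l$. By Proposition~\ref{prop:remove}, $\|A_0^*-[u^TH_l/\sqrt l]_M\|_2\le2\epsilon$ for all large $l$. For such an $l$, martingale convergence along the partitions gives a $j$ and a function $g$ on $\mathsf Y^l$, constant on products of cells of $\PP_j$, with
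\[
 |g|\le M,\qquad\|g(Y_{1:l})-A_0^*\|_2\le3\epsilon .
\]
Put $f=g/\sqrt l$. It is of the form $w^T\psi_r$ for every $r\ge\max\{j,l\}$.

Let $g_t=g(Y_{t+1:t+l})-\bE g(Y_{1:l})$ and $R_t=g_t-A_t^*$. Since $A_t^*$ is centered, $\|R_t\|_2\le3\epsilon$. Sorting the windows by their position modulo $l$ gives
\begin{equation}\label{eq:phase}
 \xi_{n,f}=\frac n{n-l+1}\cdot\frac1l\sum_{i=0}^{l-1}\sqrt{\frac ln}\sum_{b=0}^{N_i-1}\big(A^*_{i+bl}+R_{i+bl}\big),\qquad N_i=\lfloor(n-i)/l\rfloor .
\end{equation}
For each $i$, Lemma~\ref{lem:sub}(c) and Proposition~\ref{prop:remove} yield
\[
 \Big\|\sqrt{\frac ln}\sum_bA^*_{i+bl}-\frac{u^TH_n}{\sqrt n}\Big\|_2^2\to u^T\Big(\frac{\Gamma_l}l-\JJ\Big)u .
\]
The variable $R_0$ is $\FF_l$-measurable. For $b\ge2$, \eqref{eq:md} and the Markov property therefore give
\[
 |\bE[R_0R_{bl}]|=\big|\bE\big[R_0\,\bE[g_{bl}\mid\FF_l]\big]\big|\le6\epsilon M\beta_{(b-1)l}^{1/2}.
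\]
For $b=0,1$ we use the bound $9\epsilon^2$. Thus
\[
 \frac ln\Big\|\sum_bR_{i+bl}\Big\|_2^2\le27\epsilon^2+12\epsilon M\sum_{k\ge l}\beta_k^{1/2}.
\]
Inserting both estimates into \eqref{eq:phase}, we arrive at
\[
 e(f)^{1/2}\le\big(u^T(\Gamma_l/l-\JJ)u\big)^{1/2}+\Big(27\epsilon^2+12\epsilon M\sum_{k\ge l}\beta_k^{1/2}\Big)^{1/2}.
\]
As $M$ does not depend on $l$, this is at most $6\epsilon$ for large $l$. Hence $\JJ_r\to\JJ$.

\textbf{Step 3. Non-singularity.}
If $\JJ$ is non-singular, so is $\JJ_r$ for large $r$, and then $D_r$ has rank $d$. If $u^T\JJ u=0$ for some $u\ne0$, then \eqref{eq:e}, applied to all multiples of $f$, gives $D_fu=0$ for every real window function $f$, and hence for every window function.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bind}]
By Theorem~\ref{thm:info} there is an $r_1$ such that $\JJ_{r_1}$ is non-singular. Then $D_{r_1}$ has rank $d$. By Lemma~\ref{lem:clt}, inequality \eqref{eq:bind} holds for $r=r_1$ on an open ball $B$ around $\vt_0$.

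The vector $\pi_r(\vt)$ is a fixed linear function of $\pi_{r+1}(\vt)$. So the sets $\{\vt:\pi_r(\vt)\ne\pi_r(\vt_0)\}$ increase with $r$. They are open in $\Theta$ by Lemma~\ref{lem:moment}. They cover $\Theta\setminus\{\vt_0\}$ by (C.1), because the partitions generate the Borel $\sigma$-field. Hence one of them, with index $r_0\ge r_1$, contains the compact set $\Theta\setminus B$. For $r\ge r_0$, the function $|\pi_r(\vt)-\pi_r(\vt_0)|$ is bounded away from zero on $\Theta\setminus B$, and on $B$ it dominates a positive multiple of $|\pi_{r_1}(\vt)-\pi_{r_1}(\vt_0)|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ind}]
By Lemma~\ref{lem:moment}, the probability that $\max_{\vt\in\Theta_n}|\wh\pi^{\mathrm S}_{n,r}(\vt)-\pi_r(\vt)|$ exceeds $\epsilon/\sqrt n$ is at most $Cn^d(\epsilon n)^{-q}$, which tends to zero. With $|x|_\Omega^2=x^T\Omega x$ we therefore have
\begin{equation}\label{eq:nearmin}
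 |\wh\pi_{n,r}-\pi_r(\wh\vt_n^{\mathrm{Ind}})|_\Omega\le\min_{\vt\in\Theta_n}|\wh\pi_{n,r}-\pi_r(\vt)|_\Omega+o_\P(n^{-1/2}).
\end{equation}
Inserting the point of $\Theta_n$ nearest to $\vt_0$ shows that the right-hand side is $O_\P(n^{-1/2})$. By \eqref{eq:bind}, the sequence $\wh u_n=\sqrt n(\wh\vt_n^{\mathrm{Ind}}-\vt_0)$ is tight.

Let $\xi_n=\xi_{n,\psi_r}$. The vector $u_n^*=B_\Omega\xi_n$ minimizes $|\xi_n-D_ru|_\Omega$. Insert the point of $\Theta_n$ nearest to $\vt_0+u_n^*/\sqrt n$ into \eqref{eq:nearmin}. By the differentiability of $\pi_r$ at $\vt_0$,
\[
 |D_r(\wh u_n-u_n^*)|_\Omega^2=|\xi_n-D_r\wh u_n|_\Omega^2-|\xi_n-D_ru_n^*|_\Omega^2\le o_\P(1).
\]
Thus $\wh u_n=B_\Omega\xi_n+o_\P(1)$, and Lemma~\ref{lem:clt} gives the limit law. For the stated weight we have $\Omega D_r=V_r^+D_r$, so the covariance matrix is $\JJ_r^{-1}$.
\end{proof}

\subsection{Proofs of Section~\ref{sec:MLE}}

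\begin{proof}[Proof of Lemma~\ref{lem:loc}]
The first bound follows from Lemma~\ref{lem:moment} and Markov's inequality. Let $\vt=\vt_0+u/\sqrt n$. On $E_n(R)$, inequality \eqref{eq:bind} gives
\[
 \sqrt n\,|\wh\pi_{n,r_0}-\pi_{r_0}(\vt)|\ge c_{r_0}|u|-R\ge c_{r_0}|u|/2 .
\]
Hence $\E[\mathbf 1_{E_n(R)}L_n(u)]\le\P_\vt(E_n(R))\le C|u|^{-q}$, again by Lemma~\ref{lem:moment}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:incr}]
By Assumption~\ref{D}, under $\P_\vt$ the vector $\nabla_\vt\log F_n(\vt)$ is the initial score plus a sum of $n$ martingale differences. So \eqref{eq:burk} gives $\E_\vt|\nabla_\vt\log F_n(\vt)|^m\le Cn^{m/2}$ on $\Theta$. The function $F_n$ is non-negative, so its gradient vanishes at its zeros. For $\epsilon>0$ this implies
\[
 |\nabla_\vt(F_n+\epsilon)^{1/m}|\le m^{-1}F_n^{1/m}|\nabla_\vt\log F_n| .
\]
Integrate along the segment from $\vt$ to $\vt'$, let $\epsilon\to0$, and apply Minkowski's integral inequality. This yields
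\[
 \E_\Q\big|F_n(\vt)^{1/m}-F_n(\vt')^{1/m}\big|^m\le Cn^{m/2}|\vt-\vt'|^m .
\]
Now $\LL_n(\vt)^{1/m}$ is the conditional $L^m(\Q)$-norm of $F_n(\vt)^{1/m}$ given $Y_{1:n}$. By the triangle inequality for this norm, the last display also holds with $\LL_n$ in place of $F_n$. Extend $\LL_n$ to $\R^d$ by composing it with the projection onto the convex set $\Theta$, which is a contraction. Since $m>d$, the Kolmogorov--Chentsov theorem provides a continuous version. Finally, with $\vt=\vt_0+u/\sqrt n$ and $\vt'=\vt_0+v/\sqrt n$,
\[
 \E\big|L_n(u)^{1/m}-L_n(v)^{1/m}\big|^m\le\E_\Q\big|\LL_n(\vt)^{1/m}-\LL_n(\vt')^{1/m}\big|^m\le C|u-v|^m .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:MLE}]
Let $W_n=L_n^{1/m}$, extended to $\R^d$ as in the previous proof. By Lemma~\ref{lem:incr}, Kolmogorov's chaining inequality and scaling, every cube $I$ of side $\rho$ satisfies
\begin{equation}\label{eq:osc}
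 \E\sup_{u,v\in I}|W_n(u)-W_n(v)|^m\le C\rho^m .
\end{equation}

\textbf{Step 1. Tightness.}
Fix $R$. Consider a unit lattice cube at distance $j\ge\max\{1,2R/c_{r_0}\}$ from the origin, and divide it into cubes of side $\rho=1/\lceil j^{q/m}\rceil$. In each small cube $I$ which meets $U_n$, choose a point $u_I\in I\cap U_n$. If $L_n\ge1$ somewhere in $I\cap U_n$, then either $W_n(u_I)\ge\frac12$ or the oscillation of $W_n$ on $I$ is at least $\frac12$. By Lemma~\ref{lem:loc} and \eqref{eq:osc},
\[
 \P\Big(E_n(R),\ \sup_{I\cap U_n}L_n\ge1\Big)\le C(j^{-q}+\rho^m)\le Cj^{-q}.
\]
The unit cube contains at most $Cj^{qd/m}$ small cubes, so it contributes at most $Cj^{-q(1-d/m)}$. By (D.2) we have $q(1-d/m)>d$, and these bounds are summable over the lattice.

Let $\wh u_n=\sqrt n(\wh\vt_n^{\mathrm{ML}}-\vt_0)$. Since $L_n(\wh u_n)\ge L_n(0)=1$, we obtain, for all $R'$ which are large relative to $R$,
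\[
 \P(|\wh u_n|>R')\le CR^{-q}+C(R')^{d-q(1-d/m)} .
\]
Thus $(\wh u_n)$ is tight.

\textbf{Step 2. Uniform expansion.}
A fixed ball is covered by $O(\rho^{-d})$ cubes of side $\rho$. By \eqref{eq:osc}, the probability that $W_n$ oscillates by more than $\epsilon$ on one of them is at most $C\epsilon^{-m}\rho^{m-d}$. So $(W_n)$ is stochastically equicontinuous on balls. The same is true for $(L_n^*)^{1/m}$, where
\[
 L_n^*(u)=\exp\big(u^T\Delta_n-\tfrac12u^T\JJ u\big),
\]
because $\Delta_n$ is tight. Hence the pointwise convergence $W_n-(L_n^*)^{1/m}\to0$ from Theorem~\ref{thm:LAN} is uniform on balls, in probability. On a ball, $L_n^*$ is bounded away from zero in probability. It follows that
\[
 \sup_{|u|\le R'}|\log L_n(u)-\log L_n^*(u)|=o_\P(1)\qquad\text{for every }R'.
\]

\textbf{Step 3. The maximizer.}
The function $\log L_n^*$ is maximal at $u_n^*=\JJ^{-1}\Delta_n$. This sequence is tight and lies in $U_n$ with probability tending to one. Since $L_n(\wh u_n)\ge L_n(u_n^*)$, Steps 1 and 2 give
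\[
 \tfrac12(\wh u_n-u_n^*)^T\JJ(\wh u_n-u_n^*)=\log L_n^*(u_n^*)-\log L_n^*(\wh u_n)\le o_\P(1).
\]
Therefore $\wh u_n=\JJ^{-1}\Delta_n+o_\P(1)$ and $2\log L_n(\wh u_n)=\Delta_n^T\JJ^{-1}\Delta_n+o_\P(1)$. By Le Cam's third lemma, $\wh u_n-u\weak\NN(0,\JJ^{-1})$ under $\P_{\vt_0+u/\sqrt n}$ for every $u$. So the MLE is regular and attains the bound of the convolution theorem for the LAN family of Theorem~\ref{thm:LAN}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BvM}]
Let $\varpi$ be the prior density, and put $L_n=0$ outside $U_n$. The integral of $L_n^*$ is at least $\int e^{-u^T\JJ u/2}\,\mathrm du$, and the normalization of $L_n^*$ is the density of $\NN(\JJ^{-1}\Delta_n,\JJ^{-1})$. So it suffices to show that
\[
 \int\big|L_n(u)\varpi(\vt_0+u/\sqrt n)-L_n^*(u)\varpi(\vt_0)\big|\,\mathrm du=o_\P(1).
\]
For fixed $u$, the sequence $L_n(u)$ has mean at most one and converges in distribution to a variable with mean one. It is therefore uniformly integrable. By Theorem~\ref{thm:LAN}, for every $M$,
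\[
 \E\big[\mathbf 1_{\{|\Delta_n|\le M\}}|L_n(u)-L_n^*(u)|\big]\to0,
\]
and these expectations are bounded on balls. Dominated convergence, the tightness of $\Delta_n$ and the continuity of $\varpi$ at $\vt_0$ settle the integral over any ball $\{|u|\le R'\}$.

For $R'\ge2R/c_{r_0}$, Lemma~\ref{lem:loc} gives
\[
 \E\Big[\mathbf 1_{E_n(R)}\int_{|u|>R'}L_n(u)\,\mathrm du\Big]\le C(R')^{d-q},\qquad\P(E_n(R)^c)\le CR^{-q}.
\]
The integral of $L_n^*$ over $\{|u|>R'\}$ tends to zero in probability as $R'\to\infty$, uniformly in $n$, because $\Delta_n$ is tight. Since $q>d$ and $\varpi$ is bounded, the claim follows by choosing first $R$ and then $R'$ large.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:init}]
We know that $\Delta_n\weak\NN(0,\JJ)$ under $\bP$. All remainder terms are functions of the observations. It therefore suffices to show that the law of $(Y_t)_{t\ge1}$ under $\bP$ is absolutely continuous with respect to its law under $\P$.

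Let $\nu$ be a probability measure equivalent to all $G_{\vt_0}(x,\cdot)$. Under both laws, the conditional law of $Y_{1:k}$ given $(Y_t)_{t>k}$ is equivalent to $\nu^{\otimes k}$. Let $B$ be a $\P$-null set of sequences. Let $B_k$ be the set of tails $(y_t)_{t>k}$ at which the section of $B$ has positive $\nu^{\otimes k}$-measure. Then $\P((Y_t)_{t>k}\in B_k)=0$, and hence
\[
 \bP\big((Y_t)_{t\ge1}\in B\big)\le\bP\big((Y_t)_{t>k}\in B_k\big)\le\|\P(Z_k\in\cdot)-\mu\|_\TV .
\]
By (A.1) the right-hand side tends to zero as $k\to\infty$.
\end{proof}

\end{document}
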